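\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}[section]
\newtheorem{definition}[lem]{Definition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\rec}{rec}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SB}{\mathrm{SB}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_{\ell}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cQ}{\mathcal{Q}}
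\newcommand{\cJ}{\mathcal{J}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}

\begin{document}
\title[Counting points at primes of bad reduction]{Counting points at primes of bad reduction and an explicit reciprocity law for $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the trace of a lift of Frobenius on the cohomology of any variety over a $p$-adic field is the number of points of the variety over the fixed field of that lift, counted by an elementary integral. The same holds for nearby cycles. We deduce a closed formula for the local Langlands correspondence for $\GL_n$, valid for all $p$ and at every depth, which reduces to Neukirch's formula for $n=1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to carry out the point count of the Langlands-Kottwitz method at places of bad reduction, and to extract from it an explicit form of the local Langlands correspondence. In \cite{Sch13a}, Scholze computed the weight with which a point of the special fibre has to be counted, using the combinatorics of a regular model. That computation gives the semisimple trace of Frobenius and is special to Drinfeld level structures. For individual elements $\tau$ of the Weil group he introduced weights $\phi_{\tau,h}$ in \cite{Sch13b}, \cite{Sch13c}. These characterize the local Langlands correspondence, but they are defined as traces on cohomology groups, and their values have remained inexplicit. We show that every such trace is a number of points, provided that one counts on the generic fibre, over the field fixed by $\tau$.

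Our first result concerns arbitrary varieties. Let $F$ be a finite extension of $\Q_p$, and let $\tau\in W_F$ have degree $r\geq 1$, i.e. lift the $r$-th power of the geometric Frobenius. Let $L=L_\tau$ be the fixed field of $\tau$ in $\mathbb{C}_p$. It has finite residue field $k$ and value group $\Q$. Its Galois group is $\hat{\mathbb{Z}}$, with generator $\Phi=\tau$.

In Section 2 we define an integral $\int f\,d\chi$ for certain functions $f$ on $L$. It gives mass $1$ to a point, mass $1$ to an open ball, and mass $\# k$ to a closed ball. The functions that occur in practice oscillate on infinitely many small balls, and they are first averaged over finitely many digits. The integral is a finite linear combination of values of $f$ with coefficients in $\mathbb{Z}[1/p]$. Its definition uses nothing but the metric on $L$.

\begin{thmA}
Let $\cF$ be a constructible $\Ql$-sheaf on $\A^d_L$ and put $f(x)=\tr(\Phi|\cF_x)$ for $x\in L^d$. Then the iterated integral of $f$ exists, and
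\[
\tr\big(\Phi\,|\,R\Gamma_c(\A^d_{\overline{L}},\cF)\big)=\int\cdots\int f(x_1,\ldots,x_d)\,d\chi(x_1)\cdots d\chi(x_d)\ .
\]
In particular, for every locally closed subvariety $X\subset\A^d_F$,
\[
\sum_i(-1)^i\tr\big(\tau\,|\,H^i_c(X_{\overline{F}},\Ql)\big)=\chi(X(L_\tau))\ ,
\]
where the right-hand side is the integral of the characteristic function of $X(L_\tau)$.
\end{thmA}

No model of $X$ is chosen and no tameness is assumed. The formula extends by additivity to all varieties, and it localizes as follows.

\begin{thmB}
Let $\cX$ be a scheme of finite presentation over $\cO_L$, let $\cF$ be a constructible $\Ql$-sheaf on its generic fibre, and let $x\in\cX(k)$. Then
\[
\tr\big(\Phi\,|\,(R\psi\cF)_{\overline{x}}\big)=\int_{\{u\in\cX(\cO_L)\,\mid\, u\ \mathrm{reduces\ to}\ x\}}\tr(\Phi|\cF_u)\,d\chi(u)\ .
\]
\end{thmB}

For tame monodromy, traces have been expressed through points by Denef-Loeser \cite{DL02}, Nicaise-Sebag \cite{NS07} and Hrushovski-Loeser \cite{HL15}, the last using the integration theory of Hrushovski-Kazhdan \cite{HK06}. Those formulas do not see wild inertia. T. and V. Dokchitser \cite{DD22} recover a Weil representation from Frobenius traces over finite extensions; turning these into point counts requires a suitable model over each extension. What allows us to average over digits is that Galois covers of discs are radial, which was observed by Temkin \cite{Tem17}. Theorem A also gives a proof without alterations of Ochiai's theorem \cite{Och99} that these traces are independent of $\ell$.

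We turn to the reciprocity law. Let $q$ be the cardinality of the residue field of $F$, and let $D$ be the central division algebra over $F$ of invariant $1/n$. For an irreducible smooth representation $\rho$ of $D^\times$, let $\Theta_\rho$ be its character. Let $\rec(\rho)$ be the $n$-dimensional representation of $W_F$ attached to it by the Jacquet-Langlands and local Langlands correspondences, normalized so that uniformizers correspond to geometric Frobenius elements.

Let $E/F$ be totally ramified of degree $e$, and let $P$ be the Eisenstein polynomial of a uniformizer of $E$. We write $P$ as a polynomial in $t^{1/e}$, so that its leading term is $t$. Let $\cQ_P$ be the set of all series
\[
Q=t^{1/n}+\sum_{\gamma\in\Q,\ 0\leq\gamma<1/n}a_\gamma t^\gamma\ ,\qquad a_\gamma\in\cO_D\ ,\qquad\text{such that}\quad\Nrd(Q)=P\ .
\]
Here $t$ is central, and the set of exponents is required to be well-ordered modulo every power of $p$. The constant term $Q(0)$ is a uniformizer of $D$. We will identify $\cQ_P$ with the set of points of a torsor under a torus over a field like $L$. It thereby carries an integral $d\chi$ of total mass $1+q+\ldots+q^{n-1}$, cf. Definition \ref{DefStepwise} and Lemma \ref{Param}.

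\begin{thmC}
Assume that $\rec(\rho)$ is irreducible and that its restriction to $W_E$ is unramified. Then, for the geometric Frobenius $\mathrm{Frob}_E$ of $E$,
\[
\tr\big(\mathrm{Frob}_E\,|\,\rec(\rho)\big)=\frac{q^{(1-n)/2}}{\dim\rho}\int_{\cQ_P}\Theta_\rho\big(Q(0)\big)\,d\chi(Q)\ .
\]
\end{thmC}

\begin{rem}
Every $\tau\in W_F$ of degree $1$ is of the form $\mathrm{Frob}_E$ with $E$ as in the theorem: take for $E$ a large finite extension of $F$ inside $L_\tau$. The traces of these elements determine $\rec(\rho)$ if it is irreducible on inertia. Every irreducible representation of $W_F$ is induced from such a representation of the Weil group of an unramified extension. So, together with unramified automorphic induction, Theorem C determines the whole correspondence.
\end{rem}

For $n=1$ the set $\cQ_P$ consists of $P$ alone, and the theorem says that $\mathrm{Frob}_E$ corresponds to $P(0)$, the norm of a uniformizer of $E$. This is Neukirch's description of the reciprocity map \cite{Neu86}, which goes back to Dwork \cite{Dwo58}. Its relation to series with well-ordered support was studied by Efimov \cite{Efi24}. For $n>1$, explicit descriptions are known in the essentially tame case by Bushnell-Henniart \cite{BH05}, and for particular families, cf. e.g. \cite{BW16}, \cite{IT21}, \cite{LS26}. Theorem C is a single formula for all of these and for the remaining wild cases. Neither formal groups nor cohomology appear on its right-hand side.

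Finally, we return to zeta-functions. The next statement is Weil's definition of the local factor, made valid at every prime.

\begin{thmD}
Let $X$ be a variety over $F$. Then $\chi(X(L_\tau))$ is a locally constant function of $\tau$. If $N_r$ denotes its average over all $\tau\in W_F$ of degree $r$, the semisimple local factor of $X$ is
\[
\zeta^{\mathrm{ss}}(X,s)=\exp\Big(\sum_{r\geq 1}N_r\frac{q^{-rs}}{r}\Big)\ .
\]
If $X$ is the generic fibre of a proper $\cO_F$-scheme and $Y\to X$ is finite, then the weight of a point $x$ of the special fibre in the Lefschetz formula for $\tau$ on $Y$ is $\chi(Y(L_\tau)_x)$. Here $Y(L_\tau)_x$ is the set of points whose image in $X$ reduces to $x$.
\end{thmD}

For a PEL Shimura variety, this expresses the test function of \cite{Sch13c} at $x$ as the number of lifts of the $p$-divisible group to $\cO_{L_\tau}$ with a rational level structure.

\begin{rem}
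Theorem C uses the theorem of Harris-Taylor \cite{HT01} and does not reprove it. All our formulas concern traces, so they say nothing about the monodromy operator. The integrals are finite sums, but we give no bound on the number of terms.
\end{rem}

The integral is defined in Section 2, and Theorem A is proved in Section 3. Section 4 contains Theorem B and a version for rigid spaces. In Section 5 we extend the integral to functions that are algebraic only one range of digits at a time. Section 6 studies $\cQ_P$ and constructs a period map on it which preserves the integral. In Section 7 we compute the Galois action on Tate modules in terms of $Q(0)$ and prove Theorem C. Theorem D is deduced in Section 8.

Throughout, $\ell\neq p$ is a prime and $\Ql$ is identified with $\mathbb{C}$. Traces on complexes are alternating traces.

\section{Integration on the fixed field of Frobenius}

We need slightly more general fields than the $L_\tau$. In Sections 2 to 5, $L$ denotes any complete valued field of characteristic $0$, with value group $\Q$ and finite residue field $k$, all of whose finite extensions are unramified. In these sections we put $q=\#k$. We write $v$ for the valuation, $\fm\subset\cO_L$ for the maximal ideal, $C$ for the completion of $\overline{L}$, and $\Phi\in\mathrm{Gal}(\overline{L}/L)$ for the geometric Frobenius.

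For $c\in L$ and $\gamma\in\Q$ we have the closed and open balls of radius $\gamma$,
\[
B(c,\gamma)=\{x\mid v(x-c)\geq\gamma\}\ ,\qquad B^\circ(c,\gamma)=\{x\mid v(x-c)>\gamma\}\ .
\]
In $L$, the first is a disjoint union of $q$ open balls of radius $\gamma$, its residue balls. We use the same notation for the corresponding discs over $C$.

\begin{lem}\label{StableBall}
A ball in $C$ that is stable under $\Phi$ contains a point of $L$.
\end{lem}

\begin{proof}
It contains a point $x$ of some finite extension $L'$. As $L'/L$ is unramified, there is $a\in\cO_{L'}$ of trace $1$. Then $\tr_{L'/L}(ax)$ lies in the ball.
\end{proof}

\begin{definition}
A function $f$ on an open ball $\Omega\subset L$ of radius $\gamma_0$ is \emph{balanced} if there are $\gamma_0<\gamma_1<\ldots<\gamma_m$ and functions $f_0,\ldots,f_m=f$ on $\Omega$ such that
\begin{enumerate}
\item[(i)] $f_i$ is constant on open balls of radius $\gamma_i$, for $0\leq i\leq m$;
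\item[(ii)] $f_{i-1}(x)$ is the average of $f_i$ over the $q$ residue balls of $B(x,\gamma_i)$, for $1\leq i\leq m$.
\end{enumerate}
The constant $f_0$ is the \emph{mean} of $f$ on $\Omega$.
\end{definition}

Explicitly, if $c\in\Omega$ and $v(\varpi_i)=\gamma_i$, the mean is
\[
q^{-m}\sum_{a\in k^m}f\big(c+[a_1]\varpi_1+\ldots+[a_m]\varpi_m\big)\ .
\]
A further radius can always be inserted by repeating one of the $f_i$. Hence the mean is independent of the choices, and $f$ is balanced on every open ball inside $\Omega$.

Let $S\subset L$ be finite and nonempty. The closed balls meeting $S$ form a tree $T_S$. It has one unbounded end towards each point of $S$ and one towards $\infty$. Every point of $L\setminus S$ lies in a unique ball that misses $S$ and is a residue ball of some $B\in T_S$.

\begin{definition}
A function $f:L\to\Ql$ is \emph{integrable} if the following holds for some $S$. First, $f$ is balanced on every residue ball of every $B\in T_S$ that misses $S$. Let $g(B)$ be the sum of the means of $f$ on these residue balls of $B$. Second, there is a finite nonempty set $V\subset T_S$ containing the branch points such that $g$ is constant on each edge, i.e. on each interval of $T_S\setminus V$. We then put
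\begin{equation}\label{DefInt}
\int f\,d\chi=\sum_{c\in S}f(c)+\sum_{B\in V}g(B)-\sum_{\epsilon\ \mathrm{bounded\ edge}}g(\epsilon)\ .
\end{equation}
\end{definition}

\begin{lem}
The integral is independent of $S$ and $V$. Integrable functions form a vector space, on which the integral is linear.
\end{lem}

\begin{proof}
Adding a vertex on an edge $\epsilon$ adds $g(\epsilon)$ to the second sum and to the third. Now add a point $c$ to $S$. It lies in a residue ball $\Omega$ of some $B\in T_S$, with $\Omega$ missing $S$, and we may assume $B\in V$. Let $\gamma_i$, $f_i$ be as above for $\Omega$, and add the vertices $B(c,\gamma_i)$ for $1\leq i\leq m$. Then $g(B)$ decreases by $f_0$. The value of $g$ is $qf_{i-1}(c)-f_i(c)$ at the $i$-th new vertex, $(q-1)f_{i-1}(c)$ on the edge preceding it, and $(q-1)f(c)$ on the new unbounded edge. So \eqref{DefInt} changes by
\[
f(c)-f_0+\sum_{i=1}^m\big(f_{i-1}(c)-f_i(c)\big)=0\ .
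\]
Any two choices have a common enlargement, and both claims follow.
\end{proof}

Taking $S=\{0\}$, one finds that $\{0\}$, $\fm$, $\cO_L$ and $L$ have masses $1$, $1$, $q$ and $q$.

\section{The trace formula}

\begin{prop}\label{DimOne}
Theorem A holds for $d=1$.
\end{prop}

We first fix notation. Extend $\cF$ by zero to $\PP^1$, and let $U\subset\A^1_L$ be a dense open subset on which it is lisse. Choose a lattice in $\cF|_U$, and a connected Galois cover of $U_{\overline{L}}$ over which this lattice is trivial modulo the maximal ideal of its coefficient ring. Let $\nu:Y\to\PP^1_C$ be the smooth compactification of the cover and $\Gamma$ its group. Then $\nu^\ast\cF$ has pro-$\ell$ monodromy over $U$.

For an open disc or annulus $T\subset\PP^1$ defined over $L$, put
\[
\mu(T)=\tr\big(\Phi\,|\,R\Gamma(T_C,\cF)\big)\ .
\]
Let $V$ be a finite nonempty set of closed balls of $L$ which is closed under joins; the join of two balls is the smallest ball containing both. Then $V$ defines a semistable model of $\PP^1$ over $\cO_L$. The tubes of the $k$-points of its special fibre are the $\Phi$-stable components of the complement of $V$ in the Berkovich line over $C$.

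The nearby cycles are constructible and compute the cohomology of the generic fibre, cf. \cite[\S 4.2]{Hub96}, \cite[\S 4]{HS23}. Their stalks are the cohomology of the tubes, cf. \cite[\S 3.5]{Hub96}, \cite[Proposition 3.15]{Hub98}. The Grothendieck trace formula for Weil sheaves \cite[1.4]{Del80} therefore gives
\begin{equation}\label{Tubes}
\tr\big(\Phi\,|\,R\Gamma_c(\A^1_{\overline{L}},\cF)\big)=\sum_T\mu(T)\ ,
\end{equation}
where $T$ runs over these tubes. Write $A(c;\alpha,\beta)=\{\alpha<v(x-c)<\beta\}$. Comparing \eqref{Tubes} before and after adding one ball to $V$, we get for $\alpha<\gamma<\beta$
\begin{align}
\mu(B^\circ(c,\alpha))&=\mu(A(c;\alpha,\gamma))+\sum_{\Omega}\mu(\Omega)\ ,\label{AddDisc}\\
\mu(A(c;\alpha,\beta))&=\mu(A(c;\alpha,\gamma))+\mu(A(c;\gamma,\beta))+\sum_{\Omega\not\ni c}\mu(\Omega)\ ,\label{AddAnn}
\end{align}
where $\Omega$ runs over the $q$ residue balls of $B(c,\gamma)$.

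Call an open disc, resp. annulus, \emph{good} if it lies in $U$ and its preimage in $Y$ is a disjoint union of open discs, resp. annuli. Call an open disc an \emph{end disc} at $c$ if it lies in $U$ away from $c$ and its preimage is a disjoint union of open discs, each containing exactly one point above $c$.

\begin{lem}\label{Shrink}
\begin{enumerate}
\item[(i)] If $\Omega$ is a good disc, then $\nu^\ast\cF$ is constant on each component of $\nu^{-1}(\Omega)$, and $R\Gamma(\Omega,\cF)=H^0(\Omega,\cF)$.
\item[(ii)] If $A$ is a good annulus and $A'\subset A$ is a concentric annulus, then $R\Gamma(A,\cF)=R\Gamma(A',\cF)$.
\item[(iii)] If $\Omega$ is an end disc at $c$, then $R\Gamma(\Omega,\cF)=\cF_c$.
\end{enumerate}
\end{lem}

\begin{proof}
The cohomology of $\cF$ is the $\Gamma$-invariant part of that of $\nu^\ast\cF$. Modulo any power of $\ell$, the lattice in $\nu^\ast\cF$ is an iterated extension of constant sheaves over $U$. Now use that an open disc has trivial $\mathbb{F}_\ell$-cohomology, and that the $\mathbb{F}_\ell$-cohomology of an open annulus does not change under shrinking, cf. \cite[\S 6]{Ber93}.
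\end{proof}

The following lemma is where wild ramification is dealt with.

\begin{lem}\label{GoodDisc}
Let $\Omega$ be a good disc defined over $L$. Then $f$ is balanced on $\Omega(L)$, with mean $\mu(\Omega)$.
\end{lem}

\begin{proof}
Let $\gamma_0$ be the radius of $\Omega$. Let $\Omega'$ be a component of $\nu^{-1}(\Omega)$, identified with the open unit disc with coordinate $z$, and let $\Delta\subset\Gamma$ be its stabilizer. For $1\neq\delta\in\Delta$, the function $\delta z-z$ has no zero, because $\nu$ is \'etale over $\Omega$. So it has constant valuation $s_\delta\in\Q_{>0}$. Put $s_1=\infty$.

For $z_0\in\Omega'$, the zeros of $\nu(z)-\nu(z_0)$ are the points $\delta z_0$, and they are simple. Hence
\[
v\big(\nu(z)-\nu(z_0)\big)=\gamma_0+\sum_{\delta\in\Delta}v(z-\delta z_0)\ ,
\]
the constant being found by letting $z$ tend to the boundary. Put $\gamma(s)=\gamma_0+\sum_\delta\min(s,s_\delta)$. It follows that the preimage in $\Omega'$ of the open, resp. closed, disc of radius $\gamma(s)$ around $\nu(z_0)$ is the union of the open, resp. closed, discs of radius $s$ around the points $\delta z_0$. The stabilizer of the one around $z_0$ is $\{\delta\mid s_\delta>s\}$, resp. $\{\delta\mid s_\delta\geq s\}$. In particular, all open subdiscs of $\Omega$ are good.

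Let $\gamma_1<\ldots<\gamma_m$ be the distinct numbers $\gamma(s_\delta)$, $\delta\neq 1$, and put $f_i(x)=\mu(B^\circ(x,\gamma_i))$. Then $f_0=\mu(\Omega)$. Also $f_m=f$, because $\nu$ splits over $B^\circ(x,\gamma_m)$.

By the description of the stabilizers, each component above $B^\circ(x,\gamma_{i-1})$ contains exactly one closed disc above $B(x,\gamma_i)$. So it contains exactly one component above $A=A(x;\gamma_{i-1},\gamma_i)$, and this is an annulus. A finite map of annuli is an isomorphism on $\Ql$-cohomology. By Lemma \ref{Shrink}(i), the cup product
\[
H^0\big(B^\circ(x,\gamma_{i-1}),\cF\big)\otimes R\Gamma(A,\Ql)\longrightarrow R\Gamma(A,\cF)
\]
is thus an isomorphism. As $H^1(A,\Ql)=\Ql(-1)$, we get $\mu(A)=(1-q)f_{i-1}(x)$. Now \eqref{AddDisc} says that the sum of $f_i$ over the residue balls of $B(x,\gamma_i)$ is $qf_{i-1}(x)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{DimOne}]
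By semistable reduction for $Y$, there is a finite tree $\Sigma_0$ in the Berkovich line over $C$ which contains $\PP^1\setminus U$ and whose preimage is a skeleton of $Y$. Its vertices are closed discs or points of $\PP^1(\overline{L})$. Every larger tree of this kind has the same property, cf. \cite[\S 3]{Tem17}. The vertices have finite $\Phi$-orbits, so we may assume that $\Sigma_0$ is $\Phi$-stable.

By Lemma \ref{StableBall}, there is a finite nonempty $S\subset L$ such that the convex hull of $S\cup\{\infty\}$ contains the $\Phi$-fixed part of $\Sigma_0$. Let $\Sigma$ be the union of $\Sigma_0$ and this hull. The components of its complement are good discs. Choose a $\Phi$-stable finite set of vertices of $\Sigma$, closed under joins, so large that every edge is the axis of a good annulus or of an end disc. Let $V$ be the set of those vertices that are $\Phi$-stable closed discs; we may assume it is nonempty. Then $V\subset T_S$, and $V$ contains the branch points of $T_S$.

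Let $T$ be one of the tubes in \eqref{Tubes}. If $T$ contained a vertex of $\Sigma$ that is not fixed, it would contain the join of the orbit of that vertex. This join belongs to $V$, which is impossible. So $T$ is one of the following:
\begin{itemize}
\item a good residue ball of some $B\in V$ that misses $S$;
\item the good annulus $A_\epsilon$ along a bounded edge $\epsilon$ of $T_S$;
\item an end disc at a point of $S\cup\{\infty\}$.
\end{itemize}
Likewise, all residue balls along the edges of $T_S$ that miss $S$ are good.

By Lemma \ref{GoodDisc}, $f$ is balanced on all these balls, and $g(B)$ is the sum of their $\mu(\Omega)$. If $B$ lies on an edge and $A$ is an annulus along that edge around $B$, then \eqref{AddAnn} and Lemma \ref{Shrink}(ii) give $g(B)=-\mu(A)$. So $g$ is constant on edges, and $\mu(A_\epsilon)=-g(\epsilon)$ for bounded $\epsilon$. By Lemma \ref{Shrink}(iii), the end disc at $c\in S$ contributes $f(c)$ and the one at $\infty$ contributes $0$. Hence \eqref{Tubes} is equal to \eqref{DefInt}.
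\end{proof}

\begin{proof}[Proof of Theorem A]
Let $\mathrm{pr}:\A^d\to\A^{d-1}$ forget the first coordinate. By base change and Proposition \ref{DimOne}, the function $\int f\,d\chi(x_1)$ is the trace function of the constructible complex $R\mathrm{pr}_!\cF$. Conclude by induction on $d$.
\end{proof}

\section{Calculation of the nearby cycles}

Let $X$ be a variety over $L$. A function on $X(L)$ is \emph{constructible} if it is a linear combination of trace functions $x\mapsto\tr(\Phi|\cF_x)$ of constructible sheaves. Cutting $X$ into affine pieces, we see from Theorem A that
\[
\int_{X(L)}\tr(\Phi|\cF_x)\,d\chi(x)=\tr\big(\Phi\,|\,R\Gamma_c(X_{\overline{L}},\cF)\big)
\]
defines a linear form on constructible functions. It is computed by iterated integration in any coordinates and in any order. Constructible functions are stable under products, pullback, and integration along the fibres of a morphism, and Fubini's theorem holds. In particular, a morphism that is bijective on $L$-points preserves integrals. We call a subset of $X(L)$ constructible if its characteristic function is.

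\begin{lem}\label{Indicator}
For $a\in k$, there is a constructible sheaf $\mathcal{G}_a$ on $\PP^1_{\cO_L}$ which is lisse near every point of $\PP^1(k)$ and has the following trace function on $\PP^1(k)$ and $\PP^1(L)$: it is $q$ at the points that reduce to $a$, and $0$ elsewhere. Consequently, subsets of $X(L)$ defined by inequalities between valuations of regular functions are constructible.
\end{lem}

\begin{proof}
Let $h\in\cO_L[x]$ be monic quadratic with irreducible reduction. The equation
\[
y^q-y=(x-[a])^2/h(x)
\]
defines a finite cover of $\PP^1_{\cO_L}\setminus\{h=0\}$ which is \'etale along the special fibre. Let $\mathcal{G}_a$ be the direct image of $\Ql$, extended by zero. The right-hand side vanishes at $a$ and at no other point of $\PP^1(k)$, and $y^q-y$ vanishes identically on $k$. This gives the traces on $\PP^1(k)$, and Hensel's lemma gives those on $\PP^1(L)$. Thus $\fm$ and $\cO_L$ are constructible, and the last claim follows by pullback.
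\end{proof}

\begin{proof}[Proof of Theorem B]
We may assume that $\cX$ is affine. Embedding it into $\A^d$ and extending $\cF$ by zero, we may then assume $\cX=(\PP^1)^d$ and $x=(a_1,\ldots,a_d)\in k^d$. Let $\mathcal{G}=\mathcal{G}_{a_1}\boxtimes\cdots\boxtimes\mathcal{G}_{a_d}$. It is lisse near every $k$-point, so near these points $R\psi(\cF\otimes\mathcal{G})=R\psi\cF\otimes\mathcal{G}$. The trace formula on the special fibre gives
\[
\tr\big(\Phi\,|\,R\Gamma(\cX_{\overline{L}},\cF\otimes\mathcal{G})\big)=q^d\tr\big(\Phi\,|\,(R\psi\cF)_{\overline{x}}\big)\ .
\]
By Theorem A, the left-hand side is $q^d$ times the integral in Theorem B.
\end{proof}

\begin{cor}\label{Rigid}
Let $U$ be a quasicompact separated rigid space over $L$ with an \'etale map to $X^{\mathrm{an}}$, where $X$ is a smooth variety. Let $\cL$ be a local system on $U$ with finite monodromy. Then
\[
x\longmapsto\sum_{u\in U(L),\ u\mapsto x}\tr(\Phi|\cL_u)
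\]
is a constructible function on $X(L)$, and its integral is $\tr(\Phi|R\Gamma_c(U_C,\cL))$.
\end{cor}

\begin{proof}
Choose a torsor $\tilde{U}\to U$ under a finite group $\Gamma$ that trivializes $\cL$. For $g\in\Gamma$, let $\tilde{U}_g$ be the form of $\tilde{U}$ on which Frobenius acts by $g\Phi$. The function and the trace for $(U,\cL)$ are the same linear combination of those for the pairs $(\tilde{U}_g,\Ql)$. So we may assume $\cL=\Ql$.

By inclusion and exclusion, we may assume that $X\subset\A^N$ is affine and that $U$ is an affinoid mapping to $\{|x_i|\leq 1\}$. By \cite[Proposition 1.7.1]{Hub96}, $U$ is then cut out in a relative closed polydisc by equations with invertible Jacobian, and these may be taken to be polynomials. So $U$ is the rigid generic fibre of an affine $\cO_L$-scheme $\mathcal{Y}$ of finite presentation, with a morphism $\mathcal{Y}_L\to X$. Our function is the integral along the fibres of the characteristic function of $\mathcal{Y}(\cO_L)$, hence constructible. Finally, $R\Gamma_c(U_C,\Ql)=R\Gamma_c(\mathcal{Y}_{\overline{k}},R\psi\Ql)$ by \cite[\S 5.7]{Hub96}. Apply the trace formula on $\mathcal{Y}_k$ and Theorem B.
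\end{proof}

\section{Integration in steps}

The integrand of Theorem C involves truncations of series, which are not algebraic operations. It is algebraic, however, on each of finitely many ranges of digits. We extend the integral to such functions.

Let $\cX$ be a smooth affine $\cO_L$-scheme of relative dimension $d$. A \emph{level} is an ideal $\fa=\{v>\gamma\}$ with $\gamma\geq 0$, or $\fa=\{v\geq\gamma\}$ with $\gamma>0$. An \emph{$\fa$-cell} is a fibre of $\cX(\cO_L)\to\cX(\cO_L/\fa)$. \'Etale coordinates identify it with $\fa^d$, so its mass $\chi_\fa$ is $1$, resp. $q^d$. If $f$ is constructible, then so is
\[
f^\fa(x)=\chi_\fa^{-1}\int_{x'\equiv x\bmod\fa}f(x')\,d\chi(x')\ .
\]
By Fubini's theorem, $f^\fa$ and $f$ have the same integral over every cell of a level containing $\fa$.

\begin{definition}\label{DefStepwise}
A function $f$ on $\cX(\cO_L)$ is \emph{stepwise constructible} if there are levels $\fm=\fa_0\supset\ldots\supset\fa_m$ such that $f_m=f$ is constant on $\fa_m$-cells and, for $i=m,\ldots,1$, the function $f_i$ is constructible on each $\fa_{i-1}$-cell. Here $f_{i-1}=f_i^{\fa_{i-1}}$. Then $f_0$ is a function on $\cX(k)$, and we put
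\[
\int f\,d\chi=\sum_{x\in\cX(k)}f_0(x)\ .
\]
\end{definition}

By the preceding remark, inserting a further level changes nothing. As the levels are totally ordered, the integral is independent of the chain. It agrees with the previous integral if $f$ is also constructible. It is computed by finitely many integrations in one variable.

\begin{lem}\label{Invariance}
Let $\iota$ be a bijection of $\cX(\cO_L)$ that permutes the $\fa$-cells for every level $\fa$. Let $\fm=\fa_0\supset\ldots\supset\fa_m$ be levels such that, for every $i\geq 1$ and every $\fa_{i-1}$-cell $B$, the set
\[
\Gamma_B=\{(x,x')\in B\times\iota(B)\mid\iota(x)\equiv x'\bmod\fa_i\}
\]
is constructible. If $f$ is constructible and constant on $\fa_m$-cells, then $f\circ\iota$ is stepwise constructible and $\int f\circ\iota\,d\chi=\int f\,d\chi$.
\end{lem}

\begin{proof}
We show by descending induction that $(f\circ\iota)_i=f^{\fa_i}\circ\iota$. For $x\in B$,
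\[
f^{\fa_i}(\iota(x))=\chi_{\fa_i}^{-1}\int 1_{\Gamma_B}(x,x')f^{\fa_i}(x')\,d\chi(x')\ ,
\]
which is constructible in $x$. Integrate over $x\in B$ and exchange the two integrals. The fibre of $\Gamma_B$ over each $x'\in\iota(B)$ is one $\fa_i$-cell, so the result is the integral of $f^{\fa_i}$ over $\iota(B)$. This is the induction step, and the case $i=0$ gives the lemma.
\end{proof}

\section{Monic series with given reduced norm}

From now on, $k=\mathbb{F}_q$ is the residue field of $F$, $\varpi$ is a uniformizer, and $v(\varpi)=1$. Let $F_n/F$ be unramified of degree $n$, with residue field $k_n$ and arithmetic Frobenius $\sigma$. Write
\[
D=\bigoplus_{j=0}^{n-1}\Pi^jF_n\ ,\qquad\Pi a=\sigma(a)\Pi\ ,\qquad\Pi^n=\varpi\ ,\qquad v(\Pi)=\tfrac1n\ .
\]

Let $R_0$ be the ring of series $\sum_{\gamma\in\Q_{\geq 0}}a_\gamma t^\gamma$ with $a_\gamma\in\cO_F$ whose support is well-ordered modulo every power of $\varpi$. It is the ring of ramified Witt vectors of the Hahn ring $k[[t^\Q]]$. Its Frobenius $\varphi$ is $\cO_F$-linear and sends $t^\gamma$ to $t^{q\gamma}$. Put $R=\cO_D\otimes R_0$, let $\varphi$ act trivially on $\cO_D$, and define
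\[
w\Big(\sum a_\gamma t^\gamma\Big)=\min_\gamma\big(v(a_\gamma)+\gamma\big)\ .
\]
On $R[1/\varpi]$ we have $w(\varphi f)\geq w(f)$, with strict inequality if $f\neq 0$ has no constant term.

As $P=t+\varpi\cdot(\text{unit})$ is primitive of degree one, $L=(R_0/P)[1/\varpi]$ is an untilt of $k((t^\Q))$, cf. \cite{FF18}. Let $\theta:R_0\to\cO_L$ be the projection; then $v(\theta(t^\gamma))=\gamma$. The field $k((t^\Q))$ is maximal with divisible value group, so all its finite extensions are unramified. By tilting, $L$ is a field of the type considered in Section 2. It contains $E=F(\theta(t^{1/e}))$, and $\Phi$ restricts to a Frobenius lift $\tau_P\in W_E$.

Put $L_n=F_n\otimes_FL$, which is a field, and
\[
X=\{y\in L_n\mid N_{L_n/L}(y)=\varpi\}\ .
\]
Dividing $y$ by $\theta(t^{1/n})$ identifies $X$ with the set of $\cO_L$-points of a torsor under the norm one torus. Its cells are the balls for the distance $v(y-y')$, and its mass is $(q^n-1)/(q-1)$.

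For $y\in X$, make $L_n$ a right $D\otimes L$-module by letting $L_n$ act by multiplication and putting $m\cdot\Pi=y\sigma^{-1}(m)$. Write $\langle f\rangle_y=1\cdot f$, for $f\in D\otimes L$ or, via $\theta$, for $f\in R$. Thus
\[
\langle\Pi^jc\rangle_y=y_jc\ ,\qquad y_j=y\,\sigma^{-1}(y)\cdots\sigma^{1-j}(y)\ ,\qquad v(y_j)=j/n\ .
\]
For $j\geq 1$ we have
\begin{equation}\label{yj}
v(y_j-y'_j)\geq v(y-y')+(j-1)/n\ .
\end{equation}

Let $I_y$ be the annihilator of $1$. It is a maximal right ideal of $D\otimes L\cong M_n(L)$. A simple module has dimension $1$ over $L_n$, so every maximal right ideal is $I_y$ for a unique $y$. In other words, if $\SB$ is the Severi-Brauer variety of maximal right ideals of $D$, then $y\mapsto I_y$ comes from a morphism of varieties and is a bijection $X\to\SB(L)$.

\begin{lem}\label{Param}
For each $y\in X$ there is a unique $Q_y\in\cQ_P$ with $\langle Q_y\rangle_y=0$. The map $y\mapsto Q_y$ is a bijection $X\to\cQ_P$, and
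\[
w(Q_y-Q_{y'})=v(y-y')\ .
\]
All coefficients of $Q_y-t^{1/n}$ lie in $\Pi\cO_D$, and $Q_y(0)$ is a uniformizer of $D$.
\end{lem}

\begin{proof}
Let $R_<\subset R$ consist of the series with exponents $<1/n$. Its elements have unique expansions in monomials $\Pi^j[a]t^\gamma$ with $a\in k_n$, $j\geq 0$, $0\leq\gamma<1/n$. The pair $(j,\gamma)$ is determined by the value $j/n+\gamma$ of $w$, and every element of $\Q_{\geq0}$ is such a value. It follows that $f\mapsto\langle f\rangle_y$ is an isometry $(R_<,w)\to(\cO_{L_n},v)$ which is bijective on graded pieces. As $R_<$ is spherically complete, it is a bijection. In the same way, $\theta$ maps the series in $R_0$ with exponents $<1$ isometrically onto $\cO_L$. In particular $L$ is spherically complete, and hence so is $X$.

So there is a unique $Q_y\in t^{1/n}+R_<$ with $\langle Q_y\rangle_y=0$, and $w(Q_y-t^{1/n})=1/n$. This gives the last assertion. As $\theta(Q_y)\in I_y$ is not invertible, $\Nrd(Q_y)-P$ lies in the kernel of $\theta$. Its exponents are $<1$, so it is zero. Conversely, if $Q\in\cQ_P$, then $\theta(Q)$ lies in some $I_y$, whence $Q=Q_y$.

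Finally, write $Q_{y'}=t^{1/n}+\sum_{j=1}^n\Pi^jc_j$ with $c_j\in\cO_{F_n}\otimes R_0$. Then $c_1$ is a unit, and
\[
\langle Q_{y'}-Q_y\rangle_y=\langle Q_{y'}\rangle_y-\langle Q_{y'}\rangle_{y'}=\sum_{j=1}^n(y_j-y'_j)\theta(c_j)\ .
\]
The left-hand side has valuation $w(Q_y-Q_{y'})$. By \eqref{yj}, the right-hand side has valuation $v(y-y')$.
\end{proof}

We use this bijection to define the integral over $\cQ_P$.

Next we construct the period map. The infinite product that defines it is Dwork's trick, in the form used by Kisin \cite{Kis06}. For $Q=Q_y$, put
\[
A_y=Q\cdot Q(0)^{-1}\ ,\qquad Z_y=\lim_{i\to\infty}\varphi^i(A_y)\cdots\varphi^2(A_y)\varphi(A_y)\ .
\]
The constant term of $A_y$ is $1$, and all its coefficients are integral except that of $t^{1/n}$, which has valuation $-1/n$. Hence $w(\varphi^i(A_y)-1)>0$ for $i\geq 1$. This tends to $\infty$ with $i$, because modulo each power of $\varpi$ the positive exponents are bounded away from $0$. So the limit exists in the completion of $R[1/\varpi]$ for $w$, and $w(Z_y-1)>0$. Both $\varphi$ and $\theta$ extend to this completion. Write $\cJ_s$ for its subgroup $\{w\geq s\}$.

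On $D\otimes L$, put $w(\sum_{j<n}\Pi^jc_j)=\min(j/n+v(c_j))$. The map $\theta$ does not decrease $w$. The group of $z\in D\otimes L$ with $w(z-1)>0$ acts on $X$ by $I_{z\cdot y}=zI_y$. Since $zI_y$ is the annihilator of $m=\langle z^{-1}\rangle_y\in 1+\fm\cO_{L_n}$, we have
\[
z\cdot y=y\,\sigma^{-1}(m)/m\ .
\]
Together with \eqref{yj}, this shows
\begin{equation}\label{Action}
v(z\cdot y-z\cdot y')=v(y-y')\ ,\qquad v(z\cdot y-z'\cdot y)\geq w(z-z')+1/n\ .
\end{equation}
Define $\iota:X\to X$ by $\iota(y)=\theta(Z_y)\cdot y$.

\begin{lem}\label{Isometry}
The map $\iota$ is a bijective isometry.
\end{lem}

\begin{proof}
Let $y\neq y'$. By Lemma \ref{Param}, $w(A_y-A_{y'})\geq v(y-y')-1/n$. As $A_y-A_{y'}$ has no constant term, applying $\varphi$ makes this inequality strict. Therefore
\[
w(Z_y-Z_{y'})>v(y-y')-1/n\ .
\]
By \eqref{Action}, $\iota$ is an isometry, and for fixed $u\in X$ the map $y\mapsto\theta(Z_y)^{-1}\cdot u$ is strictly contracting. A strict contraction of a nonempty spherically complete ultrametric space has a fixed point \cite{PC90}. This fixed point is a preimage of $u$.
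\end{proof}

\begin{prop}\label{Layers}
The map $\iota$ satisfies the hypothesis of Lemma \ref{Invariance} for every finite initial part of the chain of levels
\[
v(y-y')>\tfrac1n\ ,\quad v(y-y')\geq\tfrac2n\ ,\quad v(y-y')>\tfrac2n\ ,\quad v(y-y')\geq\tfrac3n\ ,\quad\ldots
\]
\end{prop}

\begin{proof}
In a step from $\geq j/n$ to $>j/n$, each cell splits into finitely many cells, so $\Gamma_B$ is a finite union of products of cells. It remains to treat $B=\{y\mid v(y-y_0)>j/n\}$, where $j\geq 1$, and the condition $v(\iota(y)-y')\geq(j+1)/n$. We write $Q_0$, $A_0$, $Z_0$ for the objects attached to $y_0$, and $Q$, $A$, $Z$ for those attached to $y\in B$.

By means of $\theta$, identify
\[
\Lambda=k_n[[t^\Q]]/(t^{1/n})=\cO_{L_n}/\{v\geq 1/n\}\ ,
\]
and let $\Lambda^+$ be the maximal ideal. On $\Lambda$ we have $\varphi(\zeta)=\sigma^{-1}(\zeta)^q$, which is a polynomial map in coordinates over $L$. For $\zeta\in\Lambda$, the element $\Pi^i\zeta$ is well defined modulo $\cJ_{(i+1)/n}$.

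By Lemma \ref{Param}, $Q\equiv Q_0+\Pi^jb$ modulo $\cJ_{(j+1)/n}$ for some $b\in\Lambda^+$, and $Q(0)\equiv Q_0(0)$ modulo $\Pi^{j+1}$. As $\langle Q\rangle_y=0$, the element $b$ is determined by
\begin{equation}\label{Cond1}
v\big(\langle Q_0\rangle_y+y_jb\big)\geq(j+1)/n\ .
\end{equation}
Writing $Q_0(0)=\Pi c$, we get
\[
A\equiv A_0+\Pi^{j-1}b'\bmod\cJ_{j/n}\ ,\qquad b'=\sigma(b\overline{c}^{\,-1})\ ,
\]
where $\overline{c}\in k_n^\times$ is the reduction of $c$. Moreover, $w(\varphi(t^{1/n})Q_0(0)^{-1})=(q-1)/n\geq 1/n$. Hence $\varphi(A_0)\equiv\varphi(\alpha)$ modulo $\cJ_{1/n}$ for some $\alpha\in 1+\Lambda^+$ that depends only on $y_0$.

The element $Z_0^{-1}Z$ is the limit of the sequence
\[
Y_0=1\ ,\qquad Y_{i+1}=\varphi(A_0)^{-1}\varphi(Y_i)\varphi(A)\ .
\]
Suppose that $Y_i\equiv 1+\Pi^{j-1}\zeta$ modulo $\cJ_{j/n}$, with $\zeta\in\Lambda^+$. Multiplying out gives $Y_{i+1}\equiv 1+\Pi^{j-1}\Psi(\zeta)$, where
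\[
\Psi(\zeta)=\varphi\Big(\sigma^{1-j}(\alpha)^{-1}\big(\alpha\zeta+b'+\epsilon\zeta b'\big)\Big)\ .
\]
Here $\epsilon=1$ if $j=1$, and $\epsilon=0$ if $j\geq 2$, since then $2(j-1)\geq j$. So $Z\equiv Z_0(1+\Pi^{j-1}\zeta)$ modulo $\cJ_{j/n}$, for some $\zeta\in\Lambda^+$ with
\begin{equation}\label{Cond2}
\zeta=\Psi(\zeta)\ .
\end{equation}
This equation has only one solution in $\Lambda^+$, because $\varphi$ multiplies valuations by $q$. By \eqref{Action}, the pair $(y,y')$ lies in $\Gamma_B$ if and only if
\begin{equation}\label{Cond3}
v\Big(y'-\big(\theta(Z_0)(1+\Pi^{j-1}\zeta)\big)\cdot y\Big)\geq(j+1)/n\ .
\end{equation}

Now regard $b$ and $\zeta$ as variables in $\fm\cO_{L_n}\cong\fm^n$. By Lemma \ref{Indicator}, the conditions \eqref{Cond1}, \eqref{Cond2} and \eqref{Cond3} define a constructible set of tuples $(y,y',b,\zeta)$ with $(y,y')\in B\times\iota(B)$. Its fibre over $(y,y')$ is a product of $2n$ closed balls if $(y,y')\in\Gamma_B$, and empty otherwise. Integrating over $(b,\zeta)$ shows that $q^{2n}1_{\Gamma_B}$ is constructible.
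\end{proof}

\section{Comparison with the Lubin-Tate tower}

We recall the description of the Lubin-Tate tower by vector bundles, cf. \cite[Chapter 8]{FF18}, \cite[Lecture 24]{SW20}, \cite[\S 3]{Sch18}. Let $C$ be the completion of $\overline{L}$, and let $\mathcal{Y}/\varphi^{\mathbb{Z}}$ be the Fargues-Fontaine curve of $C^\flat$. The untilt $C$ defines a point $x\in\mathcal{Y}$, the zero of $P$. Let $(N,\varphi_N)$ be the isocrystal over $\breve{F}$ of rank $n$ and slope $-1/n$. Its endomorphism algebra is $D$, and $(N\otimes\cO_{\mathcal{Y}},\varphi_N\otimes\varphi)$ is the bundle $\cO(1/n)$.

A point $u\in\SB(C)$ is the same as a hyperplane in $N\otimes C$; the associated right ideal consists of the endomorphisms with image in that hyperplane. Let $\mathcal{E}_u\subset\cO(1/n)$ be the sheaf of sections whose value at $x$ lies in the hyperplane. It is a trivial bundle, and $V_u=H^0(\mathcal{E}_u)$ is an $F$-vector space of dimension $n$. It is the rational Tate module of any formal $\cO_F$-module with period $u$. Under the Gross-Hopkins period map, the Lubin-Tate space $\cM_\infty$ of infinite level is the $\GL_n(F)$-torsor over $\SB$ of bases of $V_u$.

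The Weil descent datum lets $\Phi$ act on $N\otimes\cO_{\mathcal{Y}}$ by $\varphi_N^{-1}\otimes\Phi$. It induces the natural $F$-structure on $\SB$. So for $u\in\SB(L)=X$, we get an automorphism $\gamma_u$ of $V_u$.

\begin{prop}\label{Monodromy}
For $y\in X$, the characteristic polynomial of $\gamma_{\iota(y)}$ is the reduced characteristic polynomial of $Q_y(0)$.
\end{prop}

\begin{proof}
Write $Q=Q_y$, $A=A_y$ and $c=Q(0)$. The space $\mathcal{Y}$ is fibred over the interval $0<s<\infty$, with Gauss valuations $w_s(\sum a_\gamma t^\gamma)=\min(v(a_\gamma)+s\gamma)$. The zero of $\varphi^i(P)$ lies over $s=q^{-i}$. We will construct a trivialization of $\mathcal{E}_{\iota(y)}$ over the region $\mathcal{Y}'=\{s<q\}$ out of series with coefficients in $D$. Such series are fixed by $\Phi$. The use of well-ordered series to solve Frobenius equations follows Kedlaya \cite{Ked04}.

The product $Z^+=Z_yA=\cdots\varphi^2(A)\varphi(A)A$ converges on all of $\mathcal{Y}$, by the argument given for $w=w_1$. It satisfies $\varphi(Z^+)=Z^+A^{-1}$. Its reduced norm has simple zeros at the zeros of $\varphi^i(P)$ for $i\geq 0$, and no others.

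Let $\mathcal{N}$ be the group of series $1+\sum_{\gamma<0}a_\gamma t^\gamma$ with $a_\gamma\in\cO_D$, $v(a_\gamma)\geq-q\gamma$, and well-ordered support modulo every power of $\Pi$. Its elements converge and are invertible on $\mathcal{Y}'$. It is stable under $\varphi^{-1}$ and under conjugation by $c$. By Lemma \ref{Param}, it contains $\varphi^{-1}(\tilde{Q})$, where $\tilde{Q}=t^{-1/n}Q$. We claim that there is $W^-\in\mathcal{N}$ with
\[
W^-=\varphi^{-1}(\tilde{Q})\,c^{-1}\varphi^{-1}(W^-)\,c\ .
\]
We solve this modulo successive powers of $\Pi$. At the $m$-th step we have to solve $\xi-c^{-1}\varphi^{-1}(\xi)c=\eta$ in $(\Pi^m\cO_D/\Pi^{m+1}\cO_D)((t^\Q))$, where $\eta$ has exponents in $[-m/(nq),0)$. A solution with exponents in the same interval is
\[
\xi=\sum_{i\geq 0}c^{-i}\varphi^{-i}(\eta)c^i\ .
\]
This sum makes sense and has well-ordered support, because for each $\delta>0$ only finitely many of its terms have exponents $\leq-\delta$. This proves the claim.

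Put $W=t^{1/(n(q-1))}W^-$. Since $A=t^{1/n}\tilde{Q}c^{-1}$, we have $\varphi(W)=AWc$. Hence $G=Z^+W\in D\otimes\cO(\mathcal{Y}')$ satisfies
\[
\varphi(G)=Gc\ .
\]
The reduced norm of $G$ has a simple zero at $x$. There, $G$ equals $\theta(Z_y)\theta(Q)$ times an invertible element, so it generates the right ideal $\theta(Z_y)I_y=I_{\iota(y)}$. The other zeros of its reduced norm in $\mathcal{Y}'$ are the Frobenius translates of $x$. So $G$ maps $N\otimes\cO_{\mathcal{Y}'}$ isomorphically onto the pullback of $\mathcal{E}_{\iota(y)}$. It transforms $c\varphi_N\otimes\varphi$ into $\varphi_N\otimes\varphi$, and it commutes with $\varphi_N^{-1}\otimes\Phi$.

The isocrystal $(N,c\varphi_N)$ has slope $0$, as $v(c)=1/n$. Therefore $G$ identifies $V_{\iota(y)}$ with $V=N^{c\varphi_N=1}$, and $V\otimes\breve{F}=N$. On $V$, the operator $\varphi_N^{-1}\otimes\Phi$ acts as $\varphi_N^{-1}=c$. Its characteristic polynomial is that of $c$ on $N$.
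\end{proof}

Let $J\subset\GL_n(F)$ be the normalizer of an Iwahori subgroup, i.e. the stabilizer of a complete lattice chain, not fixing its indexing. The quotient $\cM_J=\cM_\infty/J$ descends to a rigid space over $F$, which is \'etale over $\SB$. Its fibre over $u$ is the set of complete lattice chains in $V_u$. A finite-dimensional smooth representation $\lambda$ of $J/\varpi^{\mathbb{Z}}$ defines a local system $\cL_\lambda$ on $\cM_J$ with finite monodromy. We use the following form of the theorem of Harris-Taylor.

\begin{thm}\label{HT}
Assume that $\pi=\operatorname{c-Ind}_J^{\GL_n(F)}\lambda$ is irreducible, hence supercuspidal, and that it corresponds to the representation $\rho$ of $D^\times$. Then, as virtual representations of $W_F$,
\[
\sum_i(-1)^i\big[H^i_c(\cM_{J,\mathbb{C}_p},\cL_\lambda)\big]=(-1)^{n-1}\dim\rho\cdot\big[\rec(\rho)\otimes|\cdot|^{(1-n)/2}\big]\ .
\]
\end{thm}

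\begin{proof}
By Frobenius reciprocity, the $i$-th group is
\[
\mathrm{Hom}_{\GL_n(F)}\big(\pi^\vee,H^i_c(\cM_\infty/\varpi^{\mathbb{Z}},\Ql)\big)\ .
\]
The supercuspidal part of the cohomology is given by \cite[Theorems VII.1.3 and VII.1.5]{HT01} and Poincar\'e duality, cf. also \cite{Dat07}.
\end{proof}

\begin{lem}\label{LTIntegral}
In the situation of Theorem \ref{HT}, the function $u\mapsto\Theta_\pi(\gamma_u)$ on $X$ is constructible, and
\[
\tr\big(\tau_P\,|\,R\Gamma_c(\cM_{J,\mathbb{C}_p},\cL_\lambda)\big)=\int_X\Theta_\pi(\gamma_u)\,d\chi(u)\ .
\]
\end{lem}

\begin{proof}
Over $\breve{F}$, the space $\cM_J$ is the generic fibre of the deformation space of a complete chain of isogenies between formal $\cO_F$-modules of dimension $1$ and height $n$. The deformation ring is
\[
\cO_{\breve{F}}[[x_1,\ldots,x_n]]/(x_1\cdots x_n-\varpi)\ ,
\]
where $x_i$ is the effect of the $i$-th isogeny on Lie algebras, cf. \cite[\S 3]{TY07}. The descent datum shifts the chain by one step, so it permutes the ideals $(x_i)$ cyclically. Hence the affinoids $U_j=\{v(x_i)\geq 1/j\text{ for all }i\}$ are defined over $F$. Moreover, at an $L$-point of $\cM_J$ all $v(x_i)$ equal $1/n$, so $\cM_J(L)=U_j(L)$ for $j\geq n$.

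The Lubin-Tate spaces of finite level are algebraizable \cite[\S 2]{Str08}. By a theorem of Huber, in the form given in \cite[\S 2]{Sch13c}, the map $H^\ast_c(U_j,\cL_\lambda)\to H^\ast_c(\cM_J,\cL_\lambda)$ is therefore an isomorphism for large $j$. Apply Corollary \ref{Rigid} to $U_j\to\SB$. It expresses the trace as the integral of the constructible function that sends $u$ to the sum of $\tr(\Phi|\cL_\lambda)$ over the $L$-points of $\cM_J$ above $u$.

These points are the complete lattice chains in $V_u$ that are stable under $\gamma_u$. By Lemma \ref{Isometry} and Proposition \ref{Monodromy}, $\gamma_u$ has an Eisenstein characteristic polynomial. So it shifts any stable chain by one step, and the members of the chain are $\cO_F[\gamma_u]$-lattices. There is exactly one such chain. It allows us to regard $\gamma_u$ as an element of $J$, and the sum is $\tr\lambda(\gamma_u)$. The Frobenius formula for the character of $\pi$ at the regular elliptic element $\gamma_u$ is a sum over the same set of chains, cf. \cite[Appendix]{BH96}. So $\tr\lambda(\gamma_u)=\Theta_\pi(\gamma_u)$.
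\end{proof}

\begin{proof}[Proof of Theorem C]
We prove the formula with $\tau_P$ in place of $\mathrm{Frob}_E$, without any assumption on $E$. As $\tau_P$ is a Frobenius lift in $W_E$, this implies the theorem.

Twisting $\rho$ by $\omega\circ\Nrd$, with $\omega$ unramified, multiplies both sides by $\omega(\varpi)$. If $\rec(\rho)$ is reducible on inertia, then it is fixed by such a twist with $\omega\neq 1$, and so is $\rho$. In that case the trace of $\tau_P$ and the integrand both vanish.

So assume that $\rec(\rho)$ is irreducible on inertia. After a twist, $\varpi$ acts trivially on $\rho$. The corresponding supercuspidal representation $\pi$ of $\GL_n(F)$ has no nontrivial unramified self-twist. By \cite[\S 6.2, \S 8.4]{BK93}, the hereditary order of its type has period $n$, so that $\pi=\operatorname{c-Ind}_J^{\GL_n(F)}\lambda$ for some $\lambda$.

Put $f(u)=(-1)^{n-1}\Theta_\pi(\gamma_u)$. By Theorem \ref{HT} and Lemma \ref{LTIntegral}, $f$ is constructible and
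\[
q^{(n-1)/2}\dim\rho\cdot\tr\big(\tau_P\,|\,\rec(\rho)\big)=\int_Xf\,d\chi\ .
\]
By Proposition \ref{Monodromy} and the character identity of Jacquet-Langlands,
\[
f(\iota(y))=\Theta_\rho\big(Q_y(0)\big)\ .
\]
If $\rho$ is trivial on $1+\Pi^m\cO_D$ with $m\geq 1$, the right-hand side is constant on the cells $v(y-y')\geq(m+1)/n$, by Lemma \ref{Param}. By Lemma \ref{Isometry}, the same is true for $f$. Now Proposition \ref{Layers} and Lemma \ref{Invariance} show that $y\mapsto\Theta_\rho(Q_y(0))$ is stepwise constructible, with the same integral as $f$.
\end{proof}

\begin{rem}
The formula also holds for $\rho=\omega\circ\Nrd$, with $\omega$ any smooth character that is trivial on the norms of units of $E$. The integrand is then the constant $\omega(P(0))$, and both sides equal $\omega(P(0))\sum_{i=0}^{n-1}q^{i-(n-1)/2}$.
\end{rem}

\section{The local factor of the zeta-function}

\begin{proof}[Proof of Theorem D]
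Let $H^\ast$ be the alternating sum of the groups $H^i_c(X_{\overline{F}},\Ql)$. By Theorem A, $\chi(X(L_\tau))=\tr(\tau|H^\ast)$. By Grothendieck's monodromy theorem, an open subgroup of inertia acts trivially on the semisimplification of $H^\ast$. So this trace is locally constant in $\tau$. Its average over the elements of degree $r$ is the trace of the $r$-th power of Frobenius on the inertia invariants of the semisimplification. This is the semisimple trace, and the formula for $\zeta^{\mathrm{ss}}(X,s)$ follows from its definition.

For the second assertion, let $\cF$ be the direct image of $\Ql$ along $Y\to X$. The weight of $x$ is $\tr(\tau|(R\psi\cF)_{\overline{x}})$. The trace of $\tau$ on $\cF_u$ is the number of $L_\tau$-points of $Y$ above $u$. Theorem B and Fubini's theorem give the result.
\end{proof}

\end{document}
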